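\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bk}{\boldsymbol{\kappa}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\pa}{\partial}
\newcommand{\ent}{\mathrm{Ent}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Immersed ancient finite-entropy flows]{Classification of immersed ancient finite-entropy curve shortening flows in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

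\begin{document}

\begin{abstract}
We prove that an ancient curve shortening flow of finite entropy in $\R^n$, with self-intersections allowed, is a static line, an ancient trombone, or a flow on the unstable manifold of a closed shrinker. This removes both embeddedness and planarity from the classification of Choi--Seo--Su--Zhao.

Trombones are glued from grim reapers along parallel lines. We show that there is exactly one for each open polygon, or closed polygon with an even number of sides, in $\R^{n-1}$ and each choice of shifts along the axis.

As a consequence, an ancient flow lies in an affine subspace of dimension at most $\sqrt{2e/\pi}$ times its entropy. This constant is sharp and was conjectured by Stryker and Sun.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq2$ and let $\bL$ be $\R$ or $\mathbb S^1$. A smooth family $\gamma:\bL\times(-\infty,T)\to\R^n$ of complete immersions is an \emph{ancient curve shortening flow} if
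\begin{equation}
\gamma_t=\bk,
\end{equation}
where $\bk=\gamma_{ss}$ and $s$ is arclength. We write $M_t$ for the curve at time $t$ and $\cM$ for the flow. The curves may cross or cover themselves, and length is always counted with multiplicity. Two flows are identified if, up to reparametrization, they agree for as long as both exist.

The convex embedded ancient flows in the plane were determined by Daskalopoulos--Hamilton--Sesum \cite{DHS} and Bourni--Langford--Tinaglia \cite{BLT}. Besides static lines, they are shrinking circles, paper clips and grim reapers. Choi--Seo--Su--Zhao replaced convexity by a bound on the entropy $\ent[\cM]$, defined in \eqref{eq:entropy}. After treating entropy below three in \cite{CSSZ24}, they proved in \cite{CSSZ26} that finite entropy adds only the graphical trombones of Angenent--You \cite{AY} to this list, provided that the flow is \emph{embedded} and \emph{planar}. The entropy bound cannot be dropped, even for closed embedded curves \cite{ZOKA}.

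The other two hypotheses exclude many finite-entropy flows. Examples are the Abresch--Langer curves \cite{AL}, the self-intersecting trombones of \cite{AY}, the torus curves of Altschuler--Altschuler--Angenent--Wu \cite{AAAW}, and the space curves of Bourni--Mramor \cite{BM}. In this paper we remove both hypotheses.

\begin{theorem}\label{thm:main}
An ancient curve shortening flow in $\R^n$ with finite entropy is exactly one of the following: a static line, an ancient trombone, or a flow emerging from a closed shrinker.
\end{theorem}

We now describe the last two classes. \emph{Trombone data} consist of a unit vector $\be$, points $a_0,\dots,a_m\in\be^\perp$ with $m\geq1$ and $a_{j-1}\neq a_j$, and shifts $b_1,\dots,b_m\in\R$. The data are declared either \emph{open} or \emph{closed}; closed data must have $m$ even and $a_m=a_0$. With $v_j=\pi/|a_j-a_{j-1}|$, they define the grim reapers
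\begin{equation}\label{eq:reaper}
\cG^j_t=\Big\{\Big(b_j+(-1)^j\big(v_jt-v_j^{-1}\log\sin\pi\sigma\big)\Big)\be+(1-\sigma)a_{j-1}+\sigma a_j\;:\;0<\sigma<1\Big\}.
\end{equation}
An \emph{ancient trombone} is a flow that converges exponentially, as $t\to-\infty$, to the open or closed chain $\cG^1_t,\dots,\cG^m_t$; see Definition \ref{def:trombone}. The grim reaper is the open case with $m=1$, and the paper clip is the closed case with $m=2$.

\begin{theorem}\label{thm:trombone}
For any trombone data there is exactly one ancient trombone. Its entropy is $m+1$ in the open case and $m$ in the closed case.
\end{theorem}

For $n=2$, existence is due to \cite{AY}, and uniqueness among embedded flows to \cite{CSSZ26}. Open examples with grim reapers in perpendicular planes were built in \cite{BM}.

A \emph{closed shrinker} is a closed immersed curve $\Sigma$ with $\bk=-\Sigma^\perp/2$. It is planar, and it covers the circle of radius $\sqrt2$ or an Abresch--Langer curve one or more times \cite{AL}. A flow \emph{emerges from} $\Sigma$ if $M_t/\sqrt{-t}$ converges smoothly to $\Sigma$ as $t\to-\infty$. Let $\ell$ be the turning number of $\Sigma$ and, if $\Sigma$ is not round, let $2q$ be the number of critical points of its curvature. Put
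\begin{equation}\label{eq:index}
I(\Sigma)=(n-2)(2\ell-1)+\begin{cases}2\lfloor\sqrt2\,\ell\rfloor+1&\text{if $\Sigma$ is round,}\\ 2q&\text{otherwise.}\end{cases}
\end{equation}

\begin{theorem}\label{thm:shrinker}
The linearization of the rescaled flow at a closed shrinker $\Sigma$ has an unstable space of dimension $I(\Sigma)$. A ball in this space parametrizes a family of flows emerging from $\Sigma$, and every flow emerging from $\Sigma$ is a parabolic dilation of a member of this family.
\end{theorem}

Su--Zhao \cite{SZ} proved that finite entropy and finite total curvature are equivalent for embedded planar ancient flows. The same holds in general.

\begin{corollary}\label{cor:curvature}
An ancient flow in $\R^n$ has finite entropy if and only if $\sup_t\int_{M_t}|\bk|\,ds<\infty$. Hence Theorem \ref{thm:main} also classifies the ancient flows of finite total curvature.
\end{corollary}

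Below entropy three, neither self-intersections nor codimension produce anything new.

\begin{corollary}\label{cor:low}
An ancient flow in $\R^n$ with $\ent[\cM]<3$ is a static line, a shrinking circle, a paper clip or a grim reaper.
\end{corollary}

Colding--Minicozzi \cite{CM20} showed that an ancient curve shortening flow lies in a subspace of dimension at most $C_1\ent[\cM]$. Stryker--Sun \cite[Section 2]{SS} conjectured that the best constant is $2/\ent[\mathbb S^1]=\sqrt{2e/\pi}$. We confirm this.

\begin{corollary}\label{cor:dimension}
An ancient flow of finite entropy lies in an affine subspace of dimension at most $\sqrt{2e/\pi}\,\ent[\cM]$. Equality is attained in every even dimension.
\end{corollary}

Our terminology, and the order of the argument from asymptotic lines through nondegenerate fingers to grim reapers, follow \cite{CSSZ26}. That paper relies on ordered sheets, on the signed curvature and on areas between curves, none of which is available here. In particular, two sheets may now cross at an angle that decays arbitrarily slowly. We exclude this by showing that a flow with $N$ sheets crosses each hyperplane at most $N$ times. The count drives an improvement of flatness in the manner of Allard--Almgren \cite{AA}, whose method was applied to curves in \cite{CSSZ24} and by Q.~Sun \cite{Sun}. The latter paper treats singularities of space curves with convex projections. We recognize the tips by comparing the angle with a height function, an idea of Lotay--Schulze--Sz\'ekelyhidi \cite{LSS}. Uniqueness of trombones comes from a barrier for the linearized flow. Theorem \ref{thm:shrinker} follows the established pattern of \cite{Simon,Schulze,EW,ChM}.

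\section{Preliminaries and notation}

We write $\bt=\gamma_s$, and $B_r$ is the ball of radius $r$ about the origin. Constants may depend on the flow. The entropy \cite{CM12} is
\begin{equation}\label{eq:entropy}
\ent[\cM]=\sup_t\ent[M_t],\qquad \ent[M_t]=\sup_{X\in\R^n,\ \lambda>0}\int_{M_t}\frac{e^{-|\gamma-X|^2/4\lambda}}{\sqrt{4\pi\lambda}}\,ds .
\end{equation}
It is finite if and only if, for all $X$, $r$ and $t$,
\begin{equation}\label{eq:length}
\operatorname{length}\big(M_t\cap B_r(X)\big)\leq Cr .
\end{equation}

\begin{lemma}[properness]\label{lem:proper}
If $\ent[M_{t'}]<\infty$, then $\gamma$ is proper on $\bL\times[t',t'']$ for all $t''<T$.
\end{lemma}

\begin{proof}
Let $\bL=\R$ and $\phi(X)=\exp(-\sqrt{1+|X|^2})$. For each compact interval $J\subset\bL$,
\[
\frac{d}{dt}\int_J\phi\,ds=\int_J\big(\langle\nabla\phi,\bk\rangle-|\bk|^2\phi\big)\,ds\leq\frac14\int_J\phi\,ds .
\]
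So $\int_{|p|\geq P}\phi\,ds\to0$ as $P\to\infty$, uniformly for $t\in[t',t'']$. If $\gamma(p_k,t_k)$ stayed bounded with $|p_k|\to\infty$, the unit arcs running outward from $p_k$ would contradict this.
\end{proof}

Huisken's monotonicity formula \cite{Hui,Eck} therefore applies. With $\Phi=(4\pi|t|)^{-1/2}e^{-|\gamma|^2/4|t|}$, it reads
\begin{equation}\label{eq:huisken}
\frac d{dt}\int_{M_t}\Phi\,ds=-\int_{M_t}\Big|\bk+\frac{\gamma^\perp}{2|t|}\Big|^2\Phi\,ds .
\end{equation}
Together with \eqref{eq:length}, it shows that $\ent[M_t]$ is nonincreasing and that $\Theta:=\lim_{t\to-\infty}\int_{M_t}\Phi\,ds$ equals $\ent[\cM]$.

Call $f$ \emph{caloric} if $f_t=f_{ss}$. Affine functions of $\gamma$ are caloric, and so is $|\gamma-X|^2+2t$. If $x=\langle\gamma,\be\rangle$ with $|\be|=1$, then $x^2+2t$ and $e^{\lambda x+\lambda^2t}$ are supersolutions, because $|x_s|\leq1$.

\begin{lemma}[clearing out]\label{lem:clear}
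Let $t'<0$ and $\rho=\sqrt{|t'|}$. If $M_{t'}\cap B_{(R+2)\rho}$ lies within distance $\rho$ of a set $S$, then $M_t\cap\overline{B}_{R\rho}$ lies within distance $3\rho$ of $S$ for all $t\in[t',0]$.
\end{lemma}

\begin{proof}
If $|X|\leq R\rho$ and $\dist(X,S)>3\rho$, then $|\gamma-X|^2+2t\geq2\rho^2$ at time $t'$, and hence at all later times.
\end{proof}

We use Angenent's theorem \cite{Ang} in the following form. It follows from the statement for rectangles by covering $Z$ with finitely many rectangles whose sides contain no zeros.

\begin{lemma}[Sturm's theorem]\label{lem:sturm}
Let $f$ be caloric, and let $Z$ be a compact, relatively open subset of its zero set in $\bL\times[t',t'']$, with $Z_{t''}\neq\bL$. Then $\#Z_t$ is nonincreasing, and finite for $t>t'$. If $Z_t$ contains a multiple zero for some $t\in(t',t'')$, then $\#Z_{t''}<\#Z_{t'}$.
\end{lemma}

Given $\be$, write $\gamma=x\be+y$ with $y\perp\be$. A graph $y=U(x,t)$ moves by $U_t=U_{xx}/(1+|U_x|^2)$, so $W=U_x$ satisfies $W_t=(W_x/(1+|W|^2))_x$. Suppose $|U_x|\leq1$ on a parabolic cylinder of radius $r$. The De Giorgi--Nash and Schauder estimates, applied to each component, give
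\begin{equation}\label{eq:interior}
|\pa_x^kU|\leq C_kr^{1-k}\min\big\{\sup|U_x|,\ r^{-1}\sup|U-a|\big\}
\end{equation}
on the cylinder of radius $r/2$, for every $k\geq1$ and every constant vector $a$.

Finally, fix trombone data. For $t\ll0$, the branches of $\cG^j_t$ over $|x|\leq2$ are graphs exponentially close to $y=a_{j-1}$ and $y=a_j$. Keep the part of $\cG^j_t$ in $\{(-1)^{j-1}x\geq1\}$, and join consecutive branches over $|x|\leq1$ with a fixed cutoff function. In the open case, keep the whole first branch of $\cG^1_t$ and the whole last branch of $\cG^m_t$. Call the resulting curve $\widehat M_t$.

\begin{definition}\label{def:trombone}
An ancient flow is a \emph{trombone} with these data if, for $t\ll0$, $M_t$ is the graph over $\widehat M_t$ of a smooth normal field $V$ with $\|V(\cdot,t)\|_{C^4}=O(e^{\delta t})$ for some $\delta>0$.
\end{definition}

\section{Asymptotic behaviour of sheets}

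In Sections 3--5, $\cM$ has finite entropy and time is translated so that $T>0$. The new origin of time is arbitrary.

\subsection{Tangent flows at infinity}
For $\lambda_k\to\infty$, let $M^k_t$ be the curve $\gamma^k(\cdot,t)=\lambda_k^{-1}\gamma(\cdot,\lambda_k^2t)$. By \eqref{eq:huisken}, after passing to a subsequence, $\bk+(\gamma^k)^\perp/2|t|\to0$ in $L^2(\Phi\,ds)$ for almost every $t<0$. Call these times \emph{good}.

\begin{proposition}[dichotomy]\label{prop:dichotomy}
At a good time, a further subsequence satisfies one of the following.
\begin{enumerate}
\item[(i)] $M^k_t$ converges to $\sqrt{-t}\,\Sigma$ in $C^{1,\alpha}$ for all $\alpha<1/2$, where $\Sigma$ is a closed shrinker.
\item[(ii)] $\Theta$ is an integer $N$, and there are $N$ lines through the origin, possibly repeated, with the following property. For each $R$ and large $k$, the part of $M^k_t$ in $B_R$ consists of $N$ arcs converging in $C^1$ to these lines.
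\end{enumerate}
\end{proposition}

\begin{proof}
Parametrize by arclength from base points that stay in a bounded set, periodically if $\bL=\mathbb S^1$. The periods are bounded below, since a closed curve has total curvature at least $2\pi$. So the curves are bounded in $W^{2,2}_{loc}$ and subconverge to a solution $\sigma:\R\to\R^n$ of $\sigma''=-\sigma^\perp/2|t|$.

Such a solution is planar, and $|\sigma''|e^{-|\sigma|^2/4|t|}$ is constant. It is thus either a line through the origin or bounded. If it is bounded, \eqref{eq:length} forces the curves to be closed and of bounded length, which gives (i). Otherwise all limits are lines. By \eqref{eq:length}, there are finitely many of them and the Gaussian tails are uniformly small. Each line contributes $1$ to $\Theta$.
\end{proof}

We return to (i) in Section \ref{sec:closed}. Until the end of Section 5, assume that (i) never occurs. Sign changes on a closed curve are counted cyclically.

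\begin{proposition}[crossing bound]\label{prop:cross}
Every affine function changes sign at most $N$ times along each $M_t$.
\end{proposition}

\begin{proof}
Fix $t_0\leq0$. Choose $t_k=-\lambda_k^2$ so that $\lambda_k^{-1}M_{t_k}$ converges to a union $S$ of $N$ lines. Having more than $N$ sign changes is an open condition. So it suffices to consider $f=\langle\gamma,v\rangle-c$ with $v$ orthogonal to none of the lines.

Take $R$ so large that $|\langle X,v\rangle|\geq1$ whenever $|X|=R$ and $\dist(X,S)\leq3$. By Lemma \ref{lem:clear}, for large $k$ the function $f$ has no zero with $|\gamma|=R\lambda_k$ and $t_k\leq t\leq t_0$. At time $t_k$ it has exactly $N$ zeros in $B_{R\lambda_k}$. By Sturm's theorem it has at most $N$ there at time $t_0$, unless it vanishes identically. Let $k\to\infty$.
\end{proof}

If $N=1$, no $M_t$ contains three noncollinear points, so $\cM$ is a static line. From now on $N\geq2$.

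\begin{proposition}[sheets]\label{prop:sheets}
For any $\lambda_k\to\infty$ there are a subsequence and a unit vector $\be$ with the following property. On compact subsets of $\R^n\times(-\infty,0)$, the flows $\gamma^k$ consist of $N$ graphs over $\R\be$, called \emph{sheets}, which converge smoothly to zero. Sheets that are consecutive along the curve are traversed in opposite directions.
\end{proposition}

\begin{proof}
At a good time, let $\be_i$ and $\be_{i+1}$ be the oriented directions of the limits of two consecutive arcs. The curve leaves a large ball along $\be_i$ and returns along the ray through $-\be_{i+1}$. If $\be_{i+1}\neq-\be_i$, some linear function is positive at $\be_i$, negative at $-\be_{i+1}$ and nonzero on all the directions. It changes sign once on each of the $N$ arcs and once more outside the ball, contradicting Proposition \ref{prop:cross}. So the $N$ lines coincide and their orientations alternate.

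Choose a diagonal subsequence for countably many good times accumulating at $-\infty$ and at $0$. By Lemma \ref{lem:clear}, the limit line $\R\be$ is the same at all of them. Let $t'<t''$ be two such times, and let $(\xi,c)$ range over a bounded subset of $\be^\perp\times\R$. For large $R$ and $k$, the function $x+\langle\xi,y\rangle-c$ has no zeros on $|\gamma^k|=R$ during $[t',t'']$, by Lemma \ref{lem:clear}. It has exactly $N$ zeros in $B_R$ at both $t'$ and $t''$. By Sturm's theorem it has $N$ zeros in $B_R$, all simple, at every time in between.

Apply this with all $|\xi|\leq K$ and a sufficiently large range of $c$. The part of $M^k_t\cap B_R$ with $|x|\leq K$ then consists of $N$ graphs with $|U_x|\leq1/K$. Since $K$ is arbitrary, \eqref{eq:interior} gives smooth convergence.
\end{proof}

\subsection{Improvement of flatness}
For large $r$, put
\[
P_r=\{(p,t):|\gamma(p,t)|\leq r,\ -r^2\leq t\leq0\},\qquad h(r)=\min_L\max_{P_r}\dist(\gamma,L),
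\]
where $L$ ranges over affine lines. Let $L(r)$ be a minimizer and let $\beta(r)=h(r)/r$. Proposition \ref{prop:sheets} and Lemma \ref{lem:clear} give $\beta(r)\to0$ as $r\to\infty$.

Let $A_L(X)$ be $X$ minus its orthogonal projection onto $L$. This is an affine map with $|A_L|=\dist(\cdot,L)$. The set $\gamma(P_r)$ contains two points at distance at least $r$, and both $L(r)$ and $L(2r)$ pass within $h(2r)$ of them. Hence
\begin{equation}\label{eq:tilt}
|A_{L(2r)}(X)-A_{L(r)}(X)|\leq C\beta(2r)(r+|X|).
\end{equation}

\begin{lemma}[heights dominate slopes]\label{lem:flat}
Suppose that $r_k\to\infty$ and that $\beta(r)\leq2\beta(r_k)$ for all $r\geq r_k$. Then, for each $\lambda>1$, we have $h(r_k/\lambda)\geq h(r_k)/3$ for large $k$.
\end{lemma}

\begin{proof}
We may pass to subsequences and assume $\delta_k:=\beta(r_k)>0$. Rescale by $r_k$, and let $L_k$ be the minimizing line at unit scale. Summing \eqref{eq:tilt} over dyadic scales gives
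\begin{equation}\label{eq:growth}
\dist(\gamma^k,L_k)\leq C\delta_k\big(1+|\gamma^k|+\sqrt{|t|}\big)^{3/2}\qquad(t\leq0).
\end{equation}
The lines $L_k$ converge to the line of Proposition \ref{prop:sheets}. So, in coordinates $(x,y)$ with axis $L_k$, the sheets are graphs $U^0_k,\dots,U^{N-1}_k$. By \eqref{eq:growth} and \eqref{eq:interior}, the functions $U^i_k/\delta_k$ subconverge smoothly to ancient solutions of the heat equation with growth of order at most $3/2$. These have the form $\alpha_i+x\sigma_i$ with constant vectors $\alpha_i,\sigma_i$.

We claim that all the $\sigma_i$ are equal. Suppose $\sigma_i\neq\sigma_{i+1}$. Choose $\nu$ and $c$ so that $\langle\sigma_i,\nu\rangle>c>\langle\sigma_{i+1},\nu\rangle$ and $c\neq\langle\sigma_l,\nu\rangle$ for all $l$. For large $R$ and $k$, the affine function $\langle y,\nu\rangle-\delta_kcx$ has opposite signs at the two ends $x=\pm R$ of each sheet at time $-1$. The arc joining sheets $i$ and $i+1$ has both its ends at $x=R$ or both at $x=-R$, and the function has opposite signs at these ends too. This gives $N+1$ sign changes, a contradiction.

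Replace $L_k$ by the graph of $\delta_k(\alpha_0+x\sigma_0)$, which preserves \eqref{eq:growth}. Then $\alpha_0=0$ and all $\sigma_i=0$. Put $\alpha=\max|\alpha_i|$. For a unit vector $\nu$ and $\eta>0$, the function
\[
\langle A_{L_k}(\gamma^k),\nu\rangle-\eta\delta_k\big(|\gamma^k|^2+2t+2\big)
\]
is caloric and tends to $-\infty$ at the ends of the curve. By \eqref{eq:growth} and the convergence of the sheets, it is at most $(\alpha+o(1))\delta_k$ at $t=-1$. The maximum principle gives $\dist(\gamma^k,L_k)\leq(\alpha+3\eta+o(1))\delta_k$ on $P_1$. No line achieves less than $\delta_k$ on $P_1$, so $\alpha\geq1$.

Thus $P_{1/\lambda}$ contains two pieces of sheets that are $o(\delta_k)$-close to parallel segments of length $1/\lambda$ at distance $\alpha\delta_k\geq\delta_k$ from each other. Every line is at distance at least $\delta_k/3$ from some point of these pieces.
\end{proof}

\begin{theorem}[uniqueness of the axis]\label{thm:axis}
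There is a unit vector $\be$ such that, for all $t\leq0$,
\begin{equation}\label{eq:height}
|y|\leq C\big(1+|x|+\sqrt{|t|}\big)^{1/10}\quad\text{on }M_t .
\end{equation}
\end{theorem}

\begin{proof}
Let $B(r)=\sup_{r'\geq r}\beta(r')$ and $\lambda=6^{10}$. Choose $r'\geq\lambda r$ with $\beta(r')\geq B(\lambda r)/2$. For large $r$, Lemma \ref{lem:flat} gives
\[
B(r)\geq\beta(r'/\lambda)\geq\tfrac\lambda3\beta(r')\geq\lambda^{9/10}B(\lambda r).
\]
Hence $\beta(r)\leq Cr^{-9/10}$. By \eqref{eq:tilt}, the linear parts of $A_{L(2^j)}$ converge at the rate $2^{-9j/10}$ to the projection onto some $\be^\perp$, and $|A_{L(2^j)}(0)|\leq C2^{j/10}$. So $|y|\leq Cr^{1/10}$ on $P_r$, which implies \eqref{eq:height}.
\end{proof}

\section{Coarse asymptotics of fingers and tails}

By Proposition \ref{prop:sheets} and Theorem \ref{thm:axis}, there is $t_1<0$ such that, for $t\leq t_1$, the part of $M_t$ with $|x|\leq2\sqrt{|t|}$ consists of $N$ sheets. Their slopes tend to zero as $t\to-\infty$. We will decrease $t_1$ finitely many times.

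Label the sheets $U^0,\dots,U^m$ along the curve. Here $m=N-1$ if $\bL=\R$, while $m=N$ is even and $U^m=U^0$ if $\bL=\mathbb S^1$. Choose the sign of $\be$ so that $U^0$ is traversed in the direction $\be$. The hyperplane $x=0$ cuts $M_t$ into compact \emph{fingers} $\Gamma^j_t\subset\{(-1)^{j-1}x\geq0\}$, $1\leq j\leq m$, and two \emph{tails} if $\bL=\R$. Put $d_j(t)=\max_{\Gamma^j_t}|x|$. Then $d_j(t)\geq2\sqrt{|t|}$, and $d_j$ is nonincreasing by the maximum principle. We give arguments for fingers and tails in $\{x\geq0\}$; the others follow by reflection.

\subsection{Turning points}
The next proof is a lap number argument in the sense of Matano \cite{Mat}.

\begin{proposition}[turning points]\label{prop:lap}
For $\xi\in\be^\perp$ and $f=x+\langle\xi,y\rangle$, the derivative $f_s$ changes sign at most $m$ times along each $M_t$. Consequently $\int_{M_t}|\bk|\,ds\leq m\pi$.
\end{proposition}

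\begin{proof}
Suppose the first assertion fails at $t_0\leq0$. Then there are ordered points $p_0,\dots,p_k$ with $k>N$ (and $p_k=p_0$ if $\bL=\mathbb S^1$) at which the increments of $f(\cdot,t_0)$ alternate in sign and exceed some $2\eta>0$ in size. Call the points alternately high and low, and put $c_i=f(p_i,t_0)$.

Let $t'<t_0$. For a high point, consider the component of $\{f>c_i-\eta\}$ in $\bL\times[t',t_0]$ that contains $(p_i,t_0)$. If it is bounded, it reaches time $t'$ by the maximum principle. If it is unbounded, it contains an entire end of $\R\times[t',t_0]$, since $f$ is proper by \eqref{eq:height}. So in both cases a path in it joins $(p_i,t_0)$ to some $(p_i',t')$. For low points use $\{f<c_i+\eta\}$ instead. Paths from adjacent points are disjoint, so the $p_i'$ are ordered as the $p_i$ are.

Let $\bar f$ be $f(\cdot,t')$ truncated at $\pm K$, where $K>\max|c_i|+\eta$. Its $k$ increments along the $p_i'$ still alternate strictly. But for $t'\ll0$, the set $\{|f|\leq K\}$ lies in $|x|\leq\sqrt{|t'|}$ by \eqref{eq:height}, and $f$ is monotone on each sheet. So $\bar f$ consists of $N$ monotone pieces, a contradiction.

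By Crofton's formula, the total curvature is $\pi$ times the average, over unit vectors $v$, of the number of zeros of $\langle\bt,v\rangle$. For almost every $v$ these zeros are simple, so there are at most $m$.
\end{proof}

Take $\xi=0$ and $t\leq t_1$. The zeros of $x-c$ are isolated by Sturm's theorem. So $x$ has exactly one turning point on each finger, its \emph{tip}, and none on the tails. The tips depend continuously on $t$. They cut $M_t$ into \emph{edges}, on which $x$ is strictly monotone. The $i$-th edge is the one containing the sheet $U^i$.

\subsection{Solution in a cylinder}

\begin{lemma}[speed of a tip]\label{lem:speed}
Let $x_0\geq0$, $h>0$ and $a\in\be^\perp$. Suppose that $|y-a|\leq h$ on $\Gamma^j_t\cap\{x\geq x_0\}$ for $t\in[t',t'']$, and that $d_j(t'')>x_0+h/2$. Then
\[
d_j(t')-d_j(t'')\geq\frac{t''-t'}{2h}-\frac h2 .
\]
\end{lemma}

\begin{proof}
On this arc, $F=x+|y-a|^2/2h$ satisfies $F_t-F_{ss}=-|y_s|^2/h$ and attains its maximum in the interior. At a maximum, $F_s=0$ gives $|x_s|\leq|y_s|$, so $|y_s|^2\geq1/2$. Hence $\max F$ decreases at rate at least $1/2h$. Finally, $d_j\leq\max F\leq d_j+h/2$.
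\end{proof}

\begin{proposition}[asymptotic lines]\label{prop:lines}
There are $a_0,\dots,a_m\in\be^\perp$ such that, as $t\to-\infty$, we have $|y-a_i|\to0$ uniformly on the part of the $i$-th edge with $|x|\leq|t|^{3/5}$.
\end{proposition}

\begin{proof}
Put $D=|t|^{4/5}$. We first claim that $d_j(t)\geq D$ for $t\ll0$. Otherwise, by \eqref{eq:height}, Lemma \ref{lem:speed} applies on $[t,t/2]$ with $x_0=0$, $a=0$ and $h=C|t|^{2/25}$. It gives $d_j(t)\geq c|t|^{23/25}$, a contradiction.

So each of the $N$ edges crosses the slab $|x|\leq D$, in which $|y|\leq CD^{1/10}$. If $|\xi|\leq cD^{9/10}$, then $f=x+\langle\xi,y\rangle$ differs from $x$ by at most $D/4$ in the slab. This function must be monotone along each edge where $|x|\leq D/4$. Otherwise some level of $f$ would be crossed three times on that edge and once on each of the others, contrary to Proposition \ref{prop:cross}. Hence the edges are graphs over $|x|\leq D/4$, with
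\[
|U^i_x|\leq CD^{-9/10}=C|t|^{-18/25}.
\]
By \eqref{eq:interior} at scale $\sqrt{|t|}$, we get $|U^i_t(0,t)|\leq C|t|^{-18/25-1/2}$, which is integrable. So $U^i(0,t)$ has a limit $a_i$, and the gradient bound extends the convergence to $|x|\leq|t|^{3/5}$.
\end{proof}

\begin{lemma}[maximum principle on fingers and tails]\label{lem:PL}
Let $f$ satisfy $f_t\leq f_{ss}$ on a finger or tail for $t\leq t_1$. Suppose that $f\leq0$ where $x=0$, that $f\leq C(1+x+\sqrt{|t|})^{1/10}$, and that $\limsup_{t\to-\infty}\sup_{x\leq\sqrt{|t|}}f\leq0$. Then $f\leq0$.
\end{lemma}

\begin{proof}
For $\eta>0$, the subsolution $f-\eta(1+x)$ is negative at all sufficiently early times, on $x=0$, and far out on a tail. So it is nonpositive. Let $\eta\to0$.
\end{proof}

\begin{proposition}[solution in a cylinder]\label{prop:cylinder}
The function $y$ is bounded for $t\leq t_1$, and there is $c>0$ such that
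\begin{equation}\label{eq:linear}
d_j(t')-d_j(t'')\geq c(t''-t')-C\qquad(t'\leq t''\leq t_1).
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:PL} to $\langle y,\nu\rangle-C$ for unit vectors $\nu$. Then apply Lemma \ref{lem:speed} with $h$ constant.
\end{proof}

\section{Nondegeneracy of fingers and tip asymptotics}

\subsection{Exponential convergence of edges}

\begin{theorem}[height estimate]\label{thm:exp}
There is $\lambda>0$ such that $|y-a_i|\leq Ce^{-\lambda\rho}$ on the $i$-th edge for $t\leq t_1$. Here $\rho$ is the distance, in the coordinate $x$, to the nearest tip of that edge.
\end{theorem}

\begin{proof}
Fix $t_0\leq t_1$ and take $\lambda=c$ from \eqref{eq:linear}. If the edge ends on the right at a tip $x=d(t)$, put
\[
W_+=C_1\exp\big(\lambda(x-d(t_0))+\lambda^2(t-t_0)\big),
\]
and otherwise put $W_+=0$. Define $W_-$ symmetrically. These are supersolutions. By Proposition \ref{prop:cylinder}, we can choose $C_1$, independently of $t_0$, so that $W_++W_-\geq|y-a_i|$ at the tips of the edge for all $t\leq t_0$.

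At time $t'\ll0$, Propositions \ref{prop:lines} and \ref{prop:cylinder} give $|y-a_i|\leq\varepsilon(t')+Cx^2|t'|^{-6/5}$ on the edge, where $\varepsilon(t')\to0$. The maximum principle, applied to each $\langle y-a_i,\nu\rangle$, gives
\[
|y-a_i|\leq W_++W_-+\varepsilon(t')+C|t'|^{-6/5}\big(x^2+2(t-t')\big)
\]
for $t'\leq t\leq t_0$. Set $t=t_0$ and let $t'\to-\infty$.
\end{proof}

By \eqref{eq:linear} and \eqref{eq:interior}, there is therefore $\delta>0$ such that
\begin{equation}\label{eq:centre}
|y-a_i|=O(e^{\delta t})\ \text{ on the tails},\qquad\|U^i(\cdot,t)-a_i\|_{C^k([-2,2])}=O(e^{\delta t})\ \text{ for all }k.
\end{equation}

\subsection{Nondegeneracy of fingers}
As in \cite{CSSZ26}, we show that the tip of a degenerate finger would come from infinity in finite time.

\begin{theorem}[nondegeneracy]\label{thm:nondeg}
We have $w_j:=|a_j-a_{j-1}|>0$ for $1\leq j\leq m$.
\end{theorem}

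\begin{proof}
Suppose $a_{j-1}=a_j=a$, and put $\mu=\sqrt\delta$. By \eqref{eq:centre}, Lemma \ref{lem:PL} applies to $\langle y-a,\nu\rangle-Ce^{-\mu x+\mu^2t}$. Hence $|y-a|\leq Ce^{-\mu x}$ on $\Gamma^j_t$.

For large integers $D$, choose $t_D$ with $d_j(t_D)=D$. Then $t_D\to-\infty$. Apply Lemma \ref{lem:speed} on $[t_{D+1},t_D]$ with $x_0=D-1$ and $h=Ce^{-\mu D}<1$. It gives $t_D-t_{D+1}\leq3Ce^{-\mu D}$. This is summable, a contradiction.
\end{proof}

\subsection{Tip asymptotics}
The tangents at the two ends of a finger tend to opposite directions, so its total curvature is at least $\pi-o(1)$. By Proposition \ref{prop:lap}, it follows that
\begin{equation}\label{eq:budget}
\int_{\Gamma^j_t}|\bk|\,ds=\pi+o(1),\qquad\int_{\text{tails}}|\bk|\,ds=o(1).
\end{equation}
By Theorem \ref{thm:exp}, we can fix $K$ so that at the ends of the \emph{cap} $\Gamma^j_t\cap\{|x|\geq d_j-K\}$, the values of $y$ are within $w_j/10$ of $a_{j-1}$ and $a_j$ respectively. The caps have bounded length by \eqref{eq:length}.

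\begin{proposition}[curvature bound]\label{prop:curv}
The curvature and each of its derivatives are bounded for $t\leq t_1$.
\end{proposition}

\begin{proof}
We claim that, for some $c>0$ and all $t\ll0$, every arc $J$ of length at most $\frac12\min_jw_j$ has total curvature at most $\pi-c$. This is clear if $J$ meets $x=0$ or lies in a tail. Suppose that it fails for some $J\subset\Gamma^j_t$. By \eqref{eq:budget}, the rest of the finger has total curvature at most $c+o(1)$, so $|y_s|\leq c+o(1)$ there. Then $y$ changes by at most $w_j/2+C(c+o(1))$ along the cap. But it changes by at least $4w_j/5$. This proves the claim for small $c$.

If the curvature were unbounded, point selection and rescaling would produce a nonflat ancient flow of finite entropy whose slices have total curvature at most $\pi-c$. Such a flow is not closed, so Proposition \ref{prop:dichotomy}(i) does not occur for it. By Proposition \ref{prop:sheets}, it cannot have $N\geq2$. So it is a static line, a contradiction. The derivative bounds follow from \eqref{eq:interior}.
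\end{proof}

\begin{theorem}[convergence to grim reapers]\label{thm:tips}
There are $b_1,\dots,b_m$ such that $\cM$ is a trombone with data $\be$, $(a_i)$, $(b_j)$.
\end{theorem}

\begin{proof}
Fix a finger in $\{x\geq0\}$, and put $w=w_j$, $v=\pi/w$ and $\omega=(a_j-a_{j-1})/w$. Write $y-a_{j-1}=Y\omega+z$ with $z\perp\omega$. By \eqref{eq:centre} and Lemma \ref{lem:PL}, applied to $\langle z,\nu\rangle-Ce^{\delta t}$, we have $|z|=O(e^{\delta t})$ on the finger. Since $z$ is caloric, Proposition \ref{prop:curv} and interior estimates give $|z_s|+|z_{ss}|=O(e^{\delta t})$.

Let $\zeta=x_s+iY_s$, so that $|\zeta|^2=1-|z_s|^2$. Let $\theta$ be the continuous argument of $\zeta$ that is near $0$ at the start of the finger. From $\bt_t=\bt_{ss}+|\bk|^2\bt$ we obtain
\[
\theta_t-\theta_{ss}=2(\log|\zeta|)_s\,\theta_s=O(e^{2\delta t}).
\]
By \eqref{eq:budget}, $\theta$ has total variation at most $\pi+o(1)$ on the finger. So it ends near $\pi$ or $-\pi$. In the second case we would have $Y_s\leq o(1)$ throughout, whereas $Y$ increases by at least $4w/5$ along the cap. Hence $\theta$ ends near $\pi$.

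Now consider $\psi=\theta-vY$. It is bounded, it tends to zero uniformly on $x\leq\sqrt{|t|}$, and it is $O(e^{\delta t})$ near $x=0$. Also $\psi_t-\psi_{ss}=O(e^{2\delta t})$. Lemma \ref{lem:PL}, applied to $\pm\psi-Ce^{\delta t}$, gives $\psi=O(e^{\delta t})$. Interior estimates then give $\psi_s=O(e^{\delta t})$, that is,
\begin{equation}\label{eq:ode}
\theta_s=v\sin\theta+O(e^{\delta t}).
\end{equation}
At the tip, $\theta=\pi/2$. So $Y=w/2+O(e^{\delta t})$ there, and $d_j'=x_{ss}=-v+O(e^{\delta t})$. Therefore $d_j(t)=b_j-vt+O(e^{\delta t})$ for some $b_j$.

Measure $s$ from the tip. The angle of $\cG^j_t$ is $2\arctan e^{vs}$, which solves \eqref{eq:ode} without the error term. The equilibria $\pi$ and $0$ are linearly attracting as $s$ increases and decreases, respectively. So the two angles differ by $O(e^{\delta t})$ along the whole finger. The finger has length $O(|t|)$, so it is $O(|t|e^{\delta t})$-close to $\cG^j_t$ in $C^1$.

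Together with \eqref{eq:centre} and Proposition \ref{prop:curv}, this shows that $M_t$ is an exponentially small normal graph over $\widehat M_t$. All derivatives of the graph are bounded, so interpolation gives exponential decay in $C^4$.
\end{proof}

\section{Classification}

\subsection{Existence and uniqueness of trombones}
Fix trombone data, and parametrize $\widehat M_t$ by $\hat\gamma$ with normal velocity. In this subsection $s$, $\bt$ and $\bk$ refer to $\hat\gamma$. We write $\nabla$ and $\nabla_t$ for the normal parts of $\pa_s$ and $\pa_t$. Then $\hat\gamma_t=\bk+E$, where $E$ is supported in $|x|\leq1$ and is $O(e^{\delta_0t})$ with all derivatives, for some $\delta_0>0$.

For a small normal field $V$, the curves $\gamma=\hat\gamma+V$ move by curve shortening, up to reparametrization, if and only if $\gamma_t-\gamma_{ss}/|\gamma_s|^2$ is parallel to $\gamma_s=(1-\langle V,\bk\rangle)\bt+\nabla V$. Expanding this condition gives
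\begin{equation}\label{eq:graph}
\cL V:=\nabla_tV-\nabla^2V-\langle V,\bk\rangle\bk=-E+Q(V,\nabla V,\nabla^2V).
\end{equation}
Here $Q$ vanishes to second order at zero and is smooth with uniform bounds.

Fix $\alpha\in(0,1)$. Let $\|V\|_{k,\delta}$ be the supremum, over $t\leq t_0$, of $e^{-\delta t}$ times the uniformly local parabolic $C^{k+\alpha}$ norm of $V$ on $\bL\times[t-1,t]$.

\begin{lemma}[linear estimate]\label{lem:linear}
For every $\delta>0$ there are $t_\delta$ and $C_\delta$ with the following property. If $t_0\leq t_\delta$ and $\|W\|_{0,\delta}<\infty$, then $\cL V=W$ has a unique solution with $\|V\|_{2,\delta}<\infty$, and $\|V\|_{2,\delta}\leq C_\delta\|W\|_{0,\delta}$.
\end{lemma}

\begin{proof}
Let $\mathcal P=\pa_t-\pa_s^2-|\bk|^2$. If $\cL V=W$, then $\mathcal P|V|\leq|W|$ wherever $V\neq0$. On a grim reaper, $\mathcal P|\bk|=0$.

Let $g=\chi(x)|\bk|$, where $\chi$ is a cutoff that vanishes for $|x|\leq1$ and equals $1$ for $|x|\geq2$. With $v_*=\max v_j$, we have $\mathcal Pg=O(e^{\delta_0t})$ and $|\bk|^2\leq v_*g+O(e^{\delta_0t})$. The function $\varphi_\delta=e^{\delta t}(g+\delta/v_*)$ is comparable to $e^{\delta t}$, and for $t\ll0$ it satisfies
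\[
\mathcal P\varphi_\delta=e^{\delta t}\Big(\delta g+\frac{\delta^2}{v_*}-\frac\delta{v_*}|\bk|^2+O(e^{\delta_0t})\Big)\geq\frac{\delta^2}{2v_*}e^{\delta t}.
\]
So the bounded solution of $\cL V=W$ on $[t',t_0]$ with zero initial data obeys $|V|\leq C_\delta\|W\|_{0,\delta}\,e^{\delta t}$. Letting $t'\to-\infty$ and using Schauder estimates gives existence and the bound.

If $\cL V=0$ and $|V|\leq Ce^{\delta t}$, comparison with $\varphi_{\delta/2}$ from time $t'$ gives $|V|\leq Ce^{\delta t'/2}e^{\delta t/2}$. Letting $t'\to-\infty$ gives $V=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trombone}]
Let $0<\delta<\delta_0$. On the unit ball of $\|\cdot\|_{2,\delta}$ we have
\[
\|E\|_{0,\delta}\leq Ce^{(\delta_0-\delta)t_0},\qquad\|Q(V)-Q(V')\|_{0,\delta}\leq Ce^{\delta t_0}\|V-V'\|_{2,\delta}.
\]
So, for $t_0\ll0$, the map $V\mapsto\cL^{-1}(-E+Q(V))$ is a contraction of this ball. Its fixed point solves \eqref{eq:graph}, and all its derivatives are $O(e^{\delta t})$ by Schauder estimates. After reparametrization it gives a trombone. Any two trombones with the same data lie in the unit ball once $\delta$ is small and $t_0\ll0$. Hence they agree for $t\ll0$.

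A trombone satisfies \eqref{eq:length} for $t\ll0$, so it has finite entropy. Its tangent flow at infinity is a line of multiplicity $m+1$ or $m$, which gives the value of the entropy.

It remains to see that agreement for $t\ll0$ persists. For closed curves this is standard. For open curves it follows from the uniqueness of complete mean curvature flows with bounded second fundamental form \cite{CY}, once we bound the curvature on compact time intervals. Let $t'\ll0$ and $t''<T$. On $[t',t'']$, the map $\gamma$ is proper, and $y$ is bounded by the maximum principle. Consider an end on which $x\to+\infty$. For $|\xi|\leq1$ and large $c$, the function $x+\langle\xi,y\rangle-c$ has exactly one zero on this end at time $t'$, and at least one at each later time. By Sturm's theorem these zeros are simple. So the far end is a graph with $|U_x|<1$ for $t'<t<t''$, and \eqref{eq:interior} bounds its curvature.
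\end{proof}

\subsection{Flows emerging from closed shrinkers}\label{sec:closed}
Let $\Sigma$ be a closed shrinker. Written as a normal graph over $\Sigma$, the rescaled flow $\overline M_\tau=e^{\tau/2}M_{-e^{-\tau}}$ satisfies a quasilinear parabolic system
\begin{equation}\label{eq:rescaled}
V_\tau=LV+Q(V),\qquad LV=\nabla^2V-\tfrac12\langle\Sigma,\bt\rangle\nabla V+\langle V,\bk\rangle\bk+\tfrac12V .
\end{equation}
Here $Q$ is again of second order, and $L$ is self-adjoint for the Gaussian weight. Its spectrum in the plane was studied in \cite{EW,BS}. We give a direct computation that includes multiple covers.

\begin{lemma}[spectrum]\label{lem:spectrum}
The kernel of $L$ consists of the normal parts of infinitesimal rotations, and $L$ has $I(\Sigma)$ positive eigenvalues.
\end{lemma}

\begin{proof}
The operator splits into $n-1$ periodic Sturm--Liouville operators. For each of them, the eigenvalues satisfy $\mu_0>\mu_1\geq\mu_2>\mu_3\geq\mu_4>\cdots$, and the eigenfunctions of $\mu_{2i-1}$ and $\mu_{2i}$ have exactly $2i$ zeros.

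In each of the $n-2$ directions orthogonal to the plane of $\Sigma$, the two coordinate functions of $\Sigma$ lie in the kernel, and they correspond to rotations. Since $\Sigma$ winds monotonically $\ell$ times around the origin, they have $2\ell$ zeros. So each such direction contributes $2\ell-1$ positive eigenvalues.

In the plane of $\Sigma$, use the turning angle $\theta\in\R/2\pi\ell\mathbb Z$ as parameter and put $z=\sqrt2\,|\bk|$. Then
\[
z''+z=1/z,\qquad Lu=\tfrac12z^2(u''+u)+\tfrac12u .
\]
If $z\equiv1$, the eigenvalues are $1-j^2/2\ell^2$ for $j\in\mathbb Z$. None is zero, and $2\lfloor\sqrt2\,\ell\rfloor+1$ are positive.

Otherwise, $z'$ has $2q$ zeros, lies in the kernel, and corresponds to a rotation. Let $J$ be an interval between consecutive zeros on which $z'>0$. We have $L(zh)=z\big(\frac12(z^2h')'+h\big)$. The substitution $g=z^2h'$ therefore shows that the second Neumann eigenvalue of $L$ on $J$ is $1-\Lambda/2$, where $\Lambda$ is the first Dirichlet eigenvalue of $-g''=\Lambda g/z^2$.

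Test with $g=z'$. On $J$ we have $z'=W(z)$, where $W(r)=(c-r^2+2\log r)_+^{1/2}$ for some constant $c$. Integrating by parts and changing variables,
\begin{align*}
\int_J\Big(g'^2-\frac{2g^2}{z^2}\Big)d\theta&=\int_J(1-z^{-2})z'^2\,d\theta=\int_0^\infty(1-r^{-2})W(r)\,dr\\
&=-\int_0^1(r^{-2}-1)\big(W(r)-W(1/r)\big)\,dr<0 .
\end{align*}
The last inequality holds because $r^2-2\log r<r^{-2}+2\log r$ for $r<1$. So $\Lambda<2$, and the second Neumann eigenvalue is positive. By reflection, its eigenfunction extends to a periodic one with $2q$ zeros. Thus $\mu_{2q-1}>0=\mu_{2q}$.
\end{proof}

\begin{proposition}[exponential convergence]\label{prop:emerge}
Suppose that Proposition \ref{prop:dichotomy}(i) occurs with limit $\Sigma$. Then $\cM$ emerges from $\Sigma$, and $\|V(\tau)\|_{C^{2,\alpha}}=O(e^{\delta\tau})$ for some $\delta=\delta(\Sigma)>0$.
\end{proposition}

\begin{proof}
We follow the argument of Simon \cite{Simon,Schulze}. Let $\mathcal F$ be the Gaussian length at $t=-1$, so that $\mathcal F(\Sigma)=\Theta$. By Lemma \ref{lem:spectrum}, a curve in a small $C^{2,\alpha}$ neighbourhood $\mathcal U$ of $\Sigma$ is the graph of some $V'\perp\ker L$ over a nearby rotation of $\Sigma$. Hence, in $\mathcal U$,
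\[
|\mathcal F-\Theta|\leq C\|V'\|_{H^2}^2\leq C\|\bk+\gamma^\perp/2\|_{L^2}^2 .
\]
Put $\varrho(\tau)=(\Theta-\mathcal F(\overline M_\tau))^{1/2}$, which tends to zero as $\tau\to-\infty$. While $\overline M_\tau\in\mathcal U$, this inequality and \eqref{eq:huisken} give
\[
\varrho'\geq c\|V_\tau\|_{L^2}\qquad\text{and}\qquad\varrho'\geq c\varrho
\]
wherever $\varrho>0$. If $\varrho(\tau)=0$, the rescaled flow is stationary up to time $\tau$.

By hypothesis, $\overline M_{\tau_k}\to\Sigma$ in $C^{1,\alpha}$ for some $\tau_k\to-\infty$. Continuous dependence for \eqref{eq:rescaled} gives smooth convergence on $[\tau_k+1,\tau_k+2]$. At later times, as long as the flow remains in $\mathcal U$, we have $\|V(\tau)\|_{L^2}\leq C\varrho(\tau)+o(1)$ as $k\to\infty$. Parabolic estimates and interpolation then give $\|V(\tau)\|_{C^{2,\alpha}}\leq C\varrho(\tau)^{1/2}+o(1)$. So the flow cannot leave $\mathcal U$ before some time $\tau_0$ independent of $k$. Let $k\to\infty$ and use $\varrho(\tau)\leq Ce^{c\tau}$. Higher norms decay by parabolic estimates.
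\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shrinker}]
Let $\Pi$ be the projection onto the span $E_+$ of the eigenfunctions with positive eigenvalue. By Lemma \ref{lem:spectrum}, $\dim E_+=I(\Sigma)$. Take $\delta>0$ smaller than $\delta(\Sigma)$ and than every positive eigenvalue. Solutions of \eqref{eq:rescaled} on $(-\infty,0]$ that are $O(e^{\delta\tau})$ and have $\Pi V(0)=\xi$ are exactly the solutions of
\[
V(\tau)=e^{\tau L}\xi-\int_\tau^0e^{(\tau-\sigma)L}\,\Pi Q(V(\sigma))\,d\sigma+\int_{-\infty}^\tau e^{(\tau-\sigma)L}(1-\Pi)Q(V(\sigma))\,d\sigma .
\]
For small $\xi\in E_+$, the right side is a contraction of a small ball in the parabolic $C^{2+\alpha}$ space with weight $e^{-\delta\tau}$. This is the unstable manifold theorem \cite[Chapter 9]{Lun}; the weight makes the kernel of $L$ harmless. So each small $\xi$ determines exactly one solution in this ball.

By Proposition \ref{prop:emerge}, any flow emerging from $\Sigma$ lies in the ball, with $\xi$ small, after a translation in $\tau$. Such a translation is a parabolic dilation.
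\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If Proposition \ref{prop:dichotomy}(i) occurs, apply Proposition \ref{prop:emerge}. Otherwise, $\cM$ is a static line if $N=1$, and it is a trombone by Theorem \ref{thm:tips} if $N\geq2$. The three classes have different tangent flows at infinity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curvature}]
A curve of total curvature at most $K$ splits into at most $1+3K/\pi$ arcs of total curvature at most $\pi/3$. Each is a graph of bounded slope over a line, so \eqref{eq:length} holds.

Conversely, a trombone has total curvature at most $m\pi$ by Proposition \ref{prop:lap}. For a flow emerging from $\Sigma$, the total curvature tends to $2\pi\ell$ as $t\to-\infty$, and it is nonincreasing \cite{Alt}.
\end{proof}

For the last two corollaries we use the theorem of Baldauf--Sun \cite[Theorem A.1]{BS} that a closed shrinker of turning number $\ell$ satisfies
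\begin{equation}\label{eq:BS}
\ent[\Sigma]\geq\ell\,\ent[\mathbb S^1]=\ell\sqrt{2\pi/e}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:low}]
A trombone of entropy below three is open with $m=1$ or closed with $m=2$. Grim reapers and paper clips realize all such data, so Theorem \ref{thm:trombone} identifies it.

If $\cM$ emerges from $\Sigma$, then \eqref{eq:BS} forces $\ell=1$, since $2\sqrt{2\pi/e}>3$. So $\Sigma$ is the embedded circle and $I(\Sigma)=n+1$. Here $E_+$ is spanned by the $n$ translations and the dilation. By the inverse function theorem, shrinking circles with nearby centres and extinction times realize every small $\xi\in E_+$. So $\cM$ is a shrinking circle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dimension}]
Suppose that $M_t$ spans an affine space of dimension $D$. Prescribing alternating values at $D+1$ affinely independent points of $M_t$ gives an affine function with at least $D$ sign changes. For a line or a trombone, Proposition \ref{prop:cross} gives $D\leq N=\ent[\cM]$.

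If $\cM$ emerges from $\Sigma$, an affine function that is nonconstant on the plane of $\Sigma$ has exactly $2\ell$ zeros on $M_t$ for $t\ll0$. By Sturm's theorem and openness, every affine function has at most $2\ell$ sign changes at every time. So $D\leq2\ell\leq\sqrt{2e/\pi}\,\ent[\cM]$ by \eqref{eq:BS}.

By the maximum principle, an affine function vanishing on $M_t$ vanishes at all later times. So the affine spans of the $M_t$ are nested, and one of them contains the whole flow. Finally, the torus curve of \cite{AAAW} with frequencies $1,\dots,\ell$ spans $\R^{2\ell}$ and has entropy $\ell\sqrt{2\pi/e}$ \cite[Section 2]{SS}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} U.~Abresch and J.~Langer, \emph{The normalized curve shortening flow and homothetic solutions}, J. Differential Geom. 23 (1986).

\bibitem{AA} W.~Allard and F.~Almgren, \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981).

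\bibitem{AAAW} D.~Altschuler, S.~Altschuler, S.~Angenent and L.~Wu, \emph{The zoo of solitons for curve shortening in $\R^n$}, Nonlinearity 26 (2013).

\bibitem{Alt} S.~Altschuler, \emph{Singularities of the curve shrinking flow for space curves}, J. Differential Geom. 34 (1991).

\bibitem{Ang} S.~Angenent, \emph{The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. 390 (1988).

\bibitem{AY} S.~Angenent and Q.~You, \emph{Ancient solutions to curve shortening with finite total curvature}, Trans. Amer. Math. Soc. 374 (2021).

\bibitem{BS} J.~Baldauf and A.~Sun, \emph{Sharp entropy bounds for plane curves and dynamics of the curve shortening flow}, arXiv:1808.03936.

\bibitem{BLT} T.~Bourni, M.~Langford and G.~Tinaglia, \emph{Convex ancient solutions to curve shortening flow}, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem{BM} T.~Bourni and A.~Mramor, \emph{Nonplanar ancient curve shortening flows in $\R^3$ from grim reapers}, arXiv:2201.02134.

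\bibitem{CY} B.-L.~Chen and L.~Yin, \emph{Uniqueness and pseudolocality theorems of the mean curvature flow}, Comm. Anal. Geom. 15 (2007).

\bibitem{ChM} K.~Choi and C.~Mantoulidis, \emph{Ancient gradient flows of elliptic functionals and Morse index}, Amer. J. Math. 144 (2022).

\bibitem{CSSZ24} K.~Choi, D.-H.~Seo, W.-B.~Su and K.-W.~Zhao, \emph{Uniqueness of tangent flows at infinity for finite-entropy shortening curves}, arXiv:2405.10664.

\bibitem{CSSZ26} K.~Choi, D.-H.~Seo, W.-B.~Su and K.-W.~Zhao, \emph{Classification of ancient finite-entropy curve shortening flows}, arXiv:2603.09112.

\bibitem{CM12} T.~Colding and W.~Minicozzi, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012).

\bibitem{CM20} T.~Colding and W.~Minicozzi, \emph{Complexity of parabolic systems}, Publ. Math. IH\'ES 132 (2020).

\bibitem{DHS} P.~Daskalopoulos, R.~Hamilton and N.~Sesum, \emph{Classification of compact ancient solutions to the curve shortening flow}, J. Differential Geom. 84 (2010).

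\bibitem{Eck} K.~Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.

\bibitem{EW} C.~Epstein and M.~Weinstein, \emph{A stable manifold theorem for the curve shortening equation}, Comm. Pure Appl. Math. 40 (1987).

\bibitem{Hui} G.~Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).

\bibitem{LSS} J.~Lotay, F.~Schulze and G.~Sz\'ekelyhidi, \emph{Ancient solutions and translators of Lagrangian mean curvature flow}, Publ. Math. IH\'ES 140 (2024).

\bibitem{Lun} A.~Lunardi, \emph{Analytic semigroups and optimal regularity in parabolic problems}, Birkh\"auser, 1995.

\bibitem{Mat} H.~Matano, \emph{Nonincrease of the lap-number of a solution for a one-dimensional semilinear parabolic equation}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 29 (1982).

\bibitem{Schulze} F.~Schulze, \emph{Uniqueness of compact tangent flows in mean curvature flow}, J. Reine Angew. Math. 690 (2014).

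\bibitem{Simon} L.~Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).

\bibitem{SS} D.~Stryker and A.~Sun, \emph{Codimension bounds and rigidity of ancient mean curvature flows by the tangent flow at $-\infty$}, arXiv:1909.02535.

\bibitem{SZ} W.-B.~Su and K.-W.~Zhao, \emph{On bounds of entropy and total curvature for ancient curve shortening flows}, arXiv:2410.01924.

\bibitem{Sun} Q.~Sun, \emph{Singularities of curve shortening flow with convex projections}, arXiv:2510.14863.

\bibitem{ZOKA} Y.~Zhang, C.~Olson, I.~Khan and S.~Angenent, \emph{Nonconvex ancient solutions to curve shortening flow}, Trans. Amer. Math. Soc.

\end{thebibliography}

\end{document}
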